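\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=3cm,right=3cm,top=4cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\P}{\mathsf P}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathsf W}
\newcommand{\V}{\mathsf V}
\newcommand{\q}{\mathsf q}
\newcommand{\F}{\mathcal F}
\newcommand{\db}{\bar\partial}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[2]{\langle#1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
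\numberwithin{equation}{section}

\begin{document}

\title[A Talagrand inequality for the planar Coulomb gas]{A Talagrand inequality for the stationary planar Coulomb gas beyond the Ginibre point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fluid phase of the two-dimensional Coulomb gas extends past the determinantal inverse temperature $\beta=2$. For some $\beta_*>2$ and all $\beta<\beta_*$, the excess free energy of a stationary point process controls its squared Wasserstein distance $\W_2$ to a single process $\P_\beta$. This process is the unique minimiser of the free energy, it is the bulk limit of the finite gas, and its correlations decay exponentially. The last three properties were known for $\beta\le2$. The main ingredient is a lower bound, uniform in the number of particles, for the energy of an impurity attracted by a Fermi gas.
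\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^d$. Talagrand's inequality \cite{Ta96} says that every probability measure $\mu$ satisfies
\[
W_2^2(\mu,\gamma)\le 2\,\mathsf{Ent}(\mu\,|\,\gamma).
\]
Read through the Benamou-Brenier formula \cite{BB00,OV00}, it bounds the kinetic energy needed to bring $\mu$ to equilibrium by the excess free energy of $\mu$. In particular, the free energy has only one minimiser. For infinitely many interacting particles this last statement is a substantial one, since it rules out the coexistence of phases.

A transport distance for such systems was constructed in \cite{EHJM}. For two stationary point processes $\P,\mathsf R$ on $\R^2$ of unit intensity it is given by
\begin{equation}\label{eq:W}
\W_2^2(\P,\mathsf R)=\inf\ \E\left[\int_{\Lambda_1\times\R^2}|x-y|^2\,\q(dx,dy)\right],\qquad \Lambda_1=[-\tfrac12,\tfrac12]^2.
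\end{equation}
The infimum is taken over jointly stationary triples $(\xi,\xi',\q)$ such that $\xi\sim\P$, $\xi'\sim\mathsf R$ and $\q$ is almost surely a coupling of $\xi$ and $\xi'$. Huesmann and M\"uller \cite{HM24} gave a Benamou-Brenier formulation of $\W_2$. A principal motivation for this geometry is to obtain functional inequalities and uniqueness of free energy minimisers, following the example of the one-dimensional log-gas \cite{EHL21}. That example rests on the convexity of $-\log|x|$ on half-lines. In the plane, the Hessian of $-\log|x|$ has a negative eigenvalue everywhere.

In this article we prove a Talagrand inequality for $\W_2$ and the planar Coulomb gas, also called the one-component plasma. At inverse temperature $\beta>0$, this gas is the probability measure
\begin{equation}\label{eq:gas}
\mu_N(dz)\propto|\V(z)|^\beta e^{-\kappa|z|^2}dz\quad\text{on }\C^N,\qquad \V(z)=\prod_{i<j}(z_i-z_j),\qquad \kappa=\frac{\pi\beta}2.
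\end{equation}
Its particles fill the disc of radius $r_N=\sqrt{N/\pi}$ with unit density. For $\beta=2$ they are the eigenvalues of a Ginibre matrix. Lebl\'e and Serfaty \cite{LS17} showed that the microscopic behaviour of the gas is governed by the free energy
\[
\F_\beta(\P)=\frac\beta2\,\mathcal W(\P)+\mathcal E(\P),
\]
where $\mathcal W$ is the renormalised Coulomb energy and $\mathcal E$ is the specific relative entropy with respect to the Poisson process. Among their open questions are the uniqueness of minimisers and the existence of an infinite-volume limit. Boursier and Lebl\'e \cite{BL26} recently settled both for $\beta\le2$, and proved exponential decay of correlations in that range.

Our main result goes past the value $\beta=2$ (see Section \ref{sec:setup} for the notation).

\begin{thm}\label{thm:main}
There is $\beta_*>2$ such that the following holds for all $0<\beta<\beta_*$.
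\begin{enumerate}
\item The free energy $\F_\beta$ has a unique minimiser $\P_\beta$, and every stationary point process $\P$ of unit intensity satisfies
\begin{equation}\label{eq:talagrand}
\W_2^2(\P,\P_\beta)\le\frac8\beta\big(\F_\beta(\P)-\F_\beta(\P_\beta)\big).
\end{equation}
\item If $\limsup_N|x_N|/r_N<1$, then the gas $\mu_N$ seen from $x_N$ converges in law to $\P_\beta$.
\item If $F$ and $G$ are cylinder functions living on $B_R$ and on $\C\setminus B_{R+r}$ respectively, then
\[
|\Cov_{\P_\beta}(F,G)|\le\kappa^{-1}e^{-\sqrt\kappa\,r}\,\big(\E_{\P_\beta}|\nabla F|^2\big)^{1/2}\big(\E_{\P_\beta}|\nabla G|^2\big)^{1/2}.
\]
\end{enumerate}
\end{thm}

Thus the Ginibre process $\P_2$ lies in the interior of the fluid phase. To our knowledge, none of the three statements was known for any $\beta>2$. We stress that the gain $\beta_*-2$ given by the proof is very small and that we do not compute it. The fluid phase is expected to last until $\beta\approx140$, see \cite{Le22}.

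The proof has three parts. It starts from the splitting $|\V|^\beta=|\V|^2|\V|^{\beta-2}$. The first factor is absorbed by multiplying observables with $\V$, which makes them antisymmetric. H\"ormander's $L^2$ method then bounds variances, provided that $\kappa|z|^2-(\beta-2)\log|\V|$ is uniformly plurisubharmonic. This is so exactly when $\beta\le2$. For $\beta>2$ the complex Hessian has a negative Dirac mass on every diagonal $\{z_i=z_j\}$.

In the first and main part, we read the resulting quadratic form as the energy of one impurity which attracts $N-1$ fermions by a contact force of strength $\beta-2$. We show that this energy is at least $-C(\beta-2)$, uniformly in $N$ (Proposition \ref{prop:impurity}). An exact identity trades the contact force for a soft potential, and the Pauli principle keeps the fermions from crowding into that potential.

The bound is stable under tilts with small Hessian and under exponential weights. In the second part this yields Gaussian concentration and decay of covariances for $\mu_N$. In the third part, concentration around the rare event that the gas looks like $\P$ produces a matching, whose stationary limit proves \eqref{eq:talagrand}.

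\subsection{Connection to the literature.}
The closest earlier work is \cite{BL26}. We do not use its results, and for $\beta\le2$ we make no claim of novelty for uniqueness, convergence or decay. At arbitrary $\beta$, limit points of the gas are translation invariant and satisfy DLR equations \cite{Leb24}. The relation between Coulomb energy and the distance $\W_2$ to Lebesgue measure is studied in \cite{HL24}. A stationary Talagrand inequality for a different, non-local transport distance and a class of Papangelou processes is proved in \cite{EHS26}.

For $\beta=2$, Chafa\"i \cite{Ch26} and Suzuki \cite{Su26} found the sharp Poincar\'e inequality for symmetric observables. The combination of the Vandermonde factor with a $\db$-estimate and the holomorphic projection appears in \cite{Ch26}. Plurisubharmonicity was used earlier by Berman \cite{Berman} for deviation inequalities, and the role of circle invariance goes back to Berndtsson \cite{Be06}. Covariance identities like Lemma \ref{lem:HS} are due to Helffer and Sj\"ostrand \cite{HS94}, and we localise ours with Agmon's exponential weights.

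Lemma \ref{lem:twist} is a twisted Bochner identity of the kind introduced by Ohsawa and Takegoshi \cite{OT87}. Using kinetic energy to soften a singular interaction is an idea of Dyson \cite{Dy57}. Lemma \ref{lem:exclusion} adapts the exclusion principle for anyons: the rotation of a pair comes from Lundholm and Solovej \cite{LuSo13}, and the subdivision argument from Lundholm and Seiringer \cite{LuSe18}. What is new here is the impurity bound and its use as a substitute for positive curvature.

\subsection{Structure of the article.}
Section \ref{sec:setup} collects notation and the facts about $\mu_N$ that we quote. The impurity bound is proved in Section \ref{sec:impurity}. In Section \ref{sec:finite} we derive inequalities for the finite gas with constants independent of $N$. In Section \ref{sec:limit} we pass to stationary point processes and prove Theorem \ref{thm:main}.

\section{Setup}\label{sec:setup}

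We identify $\R^2$ with $\C$. We write $B_r(c)$ for the closed disc, $B_r=B_r(0)$, and $\partial,\db$ for the Wirtinger derivatives. A subscript $j$ on $\partial$, $\db$ or $\nabla$ refers to the variable $z_j$.

Let $\Gamma$ be the space of locally finite counting measures on $\C$, with the vague topology and the shifts $\theta_x\xi=\xi(\cdot+x)$. Let $\mathcal P_s$ be the set of stationary laws on $\Gamma$ with unit intensity. For $z\in\C^N$ put $\xi_z=\sum_i\delta_{z_i}$. The gas seen from $x$ is $\theta_x\xi_z$ with $z\sim\mu_N$.

A \emph{cylinder function} is a map $F(\xi)=\Theta(\xi(\phi_1),\dots,\xi(\phi_m))$, where $\phi_k\in C_c^\infty(\C)$ are real and $\Theta$ is real and smooth with bounded gradient. It \emph{lives on} any set containing the supports of the $\phi_k$. We set $|\nabla F|^2(\xi)=\int|\sum_k\partial_k\Theta\,\nabla\phi_k|^2d\xi$. Recall that convergence in law on $\Gamma$ can be tested on the cylinder functions $e^{-\xi(\phi)}$ with $\phi\ge0$.

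The \emph{empirical field} of $z\in\C^N$ is the probability measure on $\Gamma$ defined by
\[
L_N(z)=\frac1N\int_{B_{r_N}}\delta_{\theta_x\xi_z}\,dx.
\]
We take $\F_\beta$ to be the functional $\F^1_\beta$ of \cite{LS17}. The only deep fact about it that we need is the following.

\begin{thm}[{\cite[Theorem 1]{LS17}}]\label{thm:LS}
Let $\beta>0$. The functional $\F_\beta$ attains a finite minimum on $\mathcal P_s$. For every $\P\in\mathcal P_s$ and every weak neighbourhood $O$ of $\P$,
\[
\liminf_{N\to\infty}\frac1N\log\mu_N(L_N\in O)\ge-\big(\F_\beta(\P)-\min\F_\beta\big).
\]
\end{thm}

This is the lower bound in the large deviation principle of \cite{LS17} for the potential $\pi|x|^2$, whose equilibrium measure is Lebesgue measure on the disc $\Sigma$ of area one. It is applied at the tagged process $\mathsf{Leb}_\Sigma\otimes\P$. The tagged free energy is the integral over $\Sigma$ of the untagged one, so the two have the same minimum. We also use the classical law of large numbers (see \cite[Section 1.2]{LS17}): for $\phi\in C_c(\C)$,
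\begin{equation}\label{eq:LLN}
\frac1N\,\E_{\mu_N}\sum_i\phi(z_i/r_N)\longrightarrow\frac1\pi\int_{B_1}\phi.
\end{equation}

A function $f:\C^N\to\C$ is called \emph{regular} if it is smooth, symmetric and has bounded gradient. It has \emph{degree} $m\in\mathbb Z$ if $f(e^{it}z)=e^{imt}f(z)$ for all $t\in\R$. For example, $Z=\sum_iz_i$ is regular of degree one.

\begin{defi}
A function $\Phi=|z|^2-\chi$ is a \emph{tame potential} if $\chi$ is real, regular and of degree zero, and the eigenvalues of the complex Hessian $(\partial_j\db_k\chi)$ lie in $[-\frac12,\frac12]$.
\end{defi}

For tame $\Phi$ let $\nu^\Phi$ be the probability measure proportional to $|\V|^\beta e^{-\Phi}dz$. For $\Phi=|z|^2$ we write $\nu_N$. This is the image of $\mu_N$ under $z\mapsto\sqrt\kappa z$.

Finally, we regularise the logarithm. For $0<a\le\frac12$ choose a smooth radial probability density $p$ supported in $\{0<|z|<a\}$ with $\frac\pi2|z|^2p\le a$. This is possible because $|z|^{-2}$ is not integrable at the origin. Put $\ell=p*\log|\cdot|$ and $k=\partial\db\ell=\frac\pi2p$. Then
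\begin{equation}\label{eq:ell}
\log|z|\le\ell(z)\le\log\max(|z|,a),\qquad 0\le|z|^2k(z)\le a.
\end{equation}
We abbreviate $k_{ij}=k(z_i-z_j)$, and throughout we set
\[
\epsilon=\beta-2,\qquad \psi(z)=\epsilon\sum_{i<j}\ell(z_i-z_j)-\Phi(z),\qquad \inner uv=\int_{\C^N}u\bar v\,e^\psi\,dz.
\]
The corresponding norm is $\norm\cdot$. Let $\nu^{\Phi,a}$ be the probability measure proportional to $|\V|^2e^\psi dz$. By \eqref{eq:ell} and dominated convergence, integrals of functions of polynomial growth under $\nu^{\Phi,a}$ converge to those under $\nu^\Phi$ as $a\to0$, for fixed $N$.

\section{An impurity in a Fermi gas}\label{sec:impurity}

We begin with an identity in one complex variable.

\begin{lem}\label{lem:twist}
Let $\vartheta:\C\to\R$ be smooth and $D=\partial+\partial\vartheta$. Let $\sigma:\C\to\R$ be Lipschitz with $\partial\db\sigma\in L^1_{\mathrm{loc}}$. Then, for $u\in C_c^\infty(\C)$,
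\[
\int|\db u|^2e^\vartheta=\int\Big[(1-e^\sigma)|Du|^2+e^\sigma|\db u+u\,\db\sigma|^2+\big((1-e^\sigma)\,\partial\db\vartheta+e^\sigma\partial\db\sigma\big)|u|^2\Big]e^\vartheta.
\]
\end{lem}

\begin{proof}
By mollification we may assume that $\sigma$ is smooth. In $L^2(e^\vartheta)$ the formal adjoint of $\db$ is $-D$, and $\db D-D\db=\partial\db\vartheta$. Hence
\[
\int|\db u|^2e^\vartheta=\int\big(|Du|^2+\partial\db\vartheta\,|u|^2\big)e^\vartheta.
\]
The same formula for the pair $(e^\sigma u,\vartheta-\sigma)$ in place of $(u,\vartheta)$ reads
\[
\int e^\sigma|\db u+u\,\db\sigma|^2e^\vartheta=\int e^\sigma\big(|Du|^2+\partial\db(\vartheta-\sigma)\,|u|^2\big)e^\vartheta.
\]
Subtract the second identity from the first.
\end{proof}

Next we isolate the form of the Pauli principle that we need.

\begin{defi}
Let $S\subset\C$ be a closed square, $n\ge2$ and $a>0$. A tuple $(\rho,e_1,\dots,e_n)$ of nonnegative continuous functions on $S^n$, with $\rho$ Lipschitz, is \emph{$a$-exclusive} if the following two conditions hold.
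\begin{enumerate}[i)]
\item $|\nabla_j\rho|^2\le e_j$ almost everywhere, for every $j$.
\item Let $i\ne j$, $r>a$ and $B_{r+a}(c)\subset S$, and fix all variables other than $z_i,z_j$ outside $B_{r+a}(c)$. Then, along $(z_i,z_j)=(c+re^{\mathrm it},c-re^{\mathrm it})$,
\[
\int_0^{2\pi}(e_i+e_j)\,dt\ge\frac1{8r^2}\int_0^{2\pi}\rho^2\,dt.
\]
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:exclusion}
There is a universal constant $c_0>0$, and for each $N$ a number $b_N>0$, with the following property. If $S$ has side length $s$, $2\le n\le N$ and $a\le b_Ns$, then every $a$-exclusive tuple on $S^n$ satisfies
\[
\sum_{j=1}^n\int_{S^n}e_j\ge\frac{c_0n}{s^2}\int_{S^n}\rho^2.
\]
\end{lem}

\begin{proof}
By scaling let $s=1$. Let $E_n(a)$ be the largest constant such that $\sum_j\int e_j\ge E_n(a)\int\rho^2$ for all $a$-exclusive tuples. It increases as $a$ decreases. Call its limit as $a\to0$ simply $E_n$.

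We first check that $E_n>0$. Let $O\subset S^n$ be the set on which $(z_1+z_2)/2$ is within $\frac1{20}$ of the centre of $S$, $\frac1{20}<|z_1-z_2|/2<\frac1{10}$, and all other variables are farther than $\frac14$ from the centre. For $a\le\frac1{20}$, condition ii) gives $\int_O\rho^2\le\int_O(e_1+e_2)$. The Poincar\'e inequality on the cube $S^n$ gives
\[
\int_{S^n}\rho^2\le C_n\Big(\int_{S^n}|\nabla\rho|^2+\int_O\rho^2\Big).
\]
Together with i), this shows $E_n\ge1/(2C_n)$.

Now let $n\ge5$. Cut $S$ into four equal squares, and cut $S^n$ accordingly into $4^n$ cells. In each cell, some small square contains $m\ge n/4$ of the variables. If we freeze the others, we obtain an $a$-exclusive tuple in $m\ge2$ variables on a square of side $\frac12$. Therefore $E_n(a)\ge4\min_{n/4\le m\le n}E_m(2a)$, and so
\[
E_n\ge4\min_{n/4\le m\le n}E_m.
\]
If $E_n$ is finite, this minimum cannot be attained at $m=n$, because $E_n>0$. Induction now gives $E_n\ge2c_0n$ for all $n\ge2$, where $2c_0=\min\{1,E_2/2,E_3/3,E_4/4\}$. It remains to choose $b_N$ such that $E_n(b_N)\ge c_0n$ for $2\le n\le N$.
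\end{proof}

For the rest of this section let $0<\epsilon\le\frac12$, let $\Phi$ be tame, and let $u\in C_c^\infty(\C^N)$ be antisymmetric in $z_2,\dots,z_N$. We think of $z_1$ as the impurity and of the other variables as fermions. Put
\[
D_j=\partial_j+\partial_j\psi,\qquad \rho=|u|e^{\psi/2},\qquad e_j=2\big(|D_ju|^2+|\db_ju|^2\big)e^\psi.
\]

\begin{lem}\label{lem:pauli}
Let $S$ be a square of side at most $\frac12$, and let $J\subset\{2,\dots,N\}$ have at least two elements. Fix the variables $z_l$, $l\notin J$, outside $S$. Then $(\rho,(e_j)_{j\in J})$ is $a$-exclusive on $S^J$.
\end{lem}

\begin{proof}
Let $\Psi=ue^{\psi/2}$ and $A_j=\frac12\nabla_j^\perp\psi$, where $\nabla^\perp=(-\partial_y,\partial_x)$. If $X,Y$ are the two components of $(\nabla_j+\mathrm iA_j)\Psi$, then
\[
e^{\psi/2}D_ju=\tfrac12(X-\mathrm iY),\qquad e^{\psi/2}\db_ju=\tfrac12(X+\mathrm iY).
\]
Hence $e_j=|(\nabla_j+\mathrm iA_j)\Psi|^2$, and i) is the diamagnetic inequality.

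For ii), substitute $(z_i,z_j)=(c+\zeta,c-\zeta)$, and write $\tilde\Psi,\tilde\psi,\tilde\Phi$ for the resulting functions of $\zeta$. The function $\tilde\Psi$ is odd and $\tilde\psi$ is even. Set $y(t)=\tilde\Psi(re^{\mathrm it})$ and $b(t)=\frac r2\,\partial_r\tilde\psi(re^{\mathrm it})$. With $\tau$ the unit tangent to the circle,
\[
y'+\mathrm iby=r\,\tau\cdot\big[(\nabla_i+\mathrm iA_i)\Psi-(\nabla_j+\mathrm iA_j)\Psi\big],
\]
so $|y'+\mathrm iby|^2\le2r^2(e_i+e_j)$.

All other particles lie outside $B_{r+a}(c)$. Thus, on $\{|\zeta|\le r\}$, the function $\tilde\psi$ differs from $\epsilon\ell(2\zeta)-\tilde\Phi$ by a harmonic function. Tameness gives $0\le\partial\db\tilde\Phi\le3$. Since $a<r\le\frac14$, the divergence theorem shows that the mean of $b$ is
\[
\bar b=\frac\epsilon2-\frac1\pi\int_{|\zeta|\le r}\partial\db\tilde\Phi\ \in\ [-\tfrac12,\tfrac12].
\]
The function $b$ is $\pi$-periodic and $y(t+\pi)=-y(t)$. Hence $y(t)\exp(\mathrm i\int_0^t(b-\bar b))$ has only odd Fourier modes, and
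\[
\int_0^{2\pi}|y'+\mathrm iby|^2\ge\min_{m\text{ odd}}|m+\bar b|^2\int_0^{2\pi}|y|^2\ge\frac14\int_0^{2\pi}\rho^2.\qedhere
\]
\end{proof}

The following bound is the core of the article.

\begin{prop}\label{prop:impurity}
There is a universal constant $C_0$, and for each $N$ a number $a_N>0$, such that for all $a\le a_N$ and all $\epsilon,\Phi,u$ as above
\[
I(u):=\sum_{j=1}^N\norm{\db_ju}^2-2\epsilon\sum_{j=2}^N\int k_{1j}|u|^2e^\psi\ \ge\ -C_0\,\epsilon\,\norm u^2.
\]
\end{prop}

\begin{proof}
Step 1: Choice of the twist. Write $r=|z|$. Fix once and for all a smooth positive radial function $g$ on $\C\setminus\{0\}$ with
\[
g=-\log r-r\quad\text{for }r\le\tfrac12,\qquad g=e^{-r}\quad\text{for }r\ge1.
\]
Then $h=g+\log r$ is Lipschitz on $\C$. The function $H=\partial\db h$ is locally integrable, equals $-1/(4r)$ for $r<\frac12$, and is $O(e^{-r})$ for $r\ge\frac12$. Define
\[
\sigma=\epsilon(\ell-h),\qquad v=e^\sigma.
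\]
By \eqref{eq:ell} we have $-\epsilon g\le\sigma\le0$, with $\sigma=-\epsilon g$ for $r\ge a$. In particular $0\le1-v\le\epsilon g$. Moreover $\partial\db\sigma=\epsilon(k-H)$. From now on, a subscript $j$ on $\sigma$, $v$, $g$ or $H$ means evaluation at $z_j-z_1$.

\medskip
Step 2: Removing the contact term. Let $j\ge2$. We apply Lemma \ref{lem:twist} in the variable $z_j$, with weight $\psi$ and twist $\sigma_j$. Since $k\ge0$ and $\Phi$ is tame, $\partial_j\db_j\psi\ge\epsilon k_{1j}-2$. The coefficient of $|u|^2$ in the lemma is therefore at least
\[
(1-v_j)(\epsilon k_{1j}-2)+\epsilon v_j(k_{1j}-H_j)\ \ge\ \epsilon\,(k_{1j}-2g_j-v_jH_j).
\]
We also apply the lemma in the variable $z_1$, with twist $\sum_{j\ge2}\sigma_j\le0$. Here $\partial_1\db_1\psi\ge\epsilon\sum_jk_{1j}-2$. With $v_*=\prod_jv_j$ we have $0\le1-v_*\le\epsilon\sum_jg_j$, so the coefficient of $|u|^2$ is at least
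\[
(1-v_*)\Big(\epsilon\sum_jk_{1j}-2\Big)+\epsilon v_*\sum_j(k_{1j}-H_j)\ \ge\ \epsilon\sum_j\big(k_{1j}-2g_j-(H_j)_+\big).
\]
For $z_1$ we discard the two nonnegative gradient terms. When we add the $N$ inequalities, the impurity and the fermion $j$ each contribute $\epsilon k_{1j}$, and the contact term cancels exactly. We obtain
\begin{equation}\label{eq:soft}
I(u)\ge\sum_{j\ge2}\int\Big[(1-v_j)|D_ju|^2+v_j|\db_ju+u\,\db_j\sigma_j|^2-\epsilon\,U(z_j-z_1)|u|^2\Big]e^\psi,
\end{equation}
where $U=4g+H_++vH$.

\medskip
Step 3: Removing a core around the impurity. For $r<\frac12$ we have $v\ge e^{-\epsilon g}\ge r^{\epsilon}\ge r^{1/2}$, and hence
\[
U\le4\log(1/r)-\tfrac14r^{-1/2}.
\]
So there is a universal $r_0\in(0,\frac14)$ such that $U\le0$ on the square $S_0=[-r_0/2,r_0/2]^2$. The integrand in \eqref{eq:soft} is nonnegative when $z_j-z_1\in S_0$.

Assume $a\le r_0/2$. Outside $S_0$ we have $\sigma=-\epsilon g$, and $g$ is comparable to $e^{-r}$. Thus, with universal constants,
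\[
\min(v,1-v)\ge c\,\epsilon\,e^{-r},\qquad|\db\sigma|\le C,\qquad U\le Ce^{-r}.
\]
Using $|\db_ju+u\,\db_j\sigma_j|^2\ge\frac12|\db_ju|^2-C^2|u|^2$, we find universal $c_1,C_1>0$ such that
\begin{equation}\label{eq:outside}
I(u)\ge\epsilon\sum_{j\ge2}\int_{\{z_j-z_1\notin S_0\}}e^{-|z_j-z_1|}\big(c_1e_j-C_1\rho^2\big)\,dz.
\end{equation}

\medskip
Step 4: Exclusion. Fix a universal $s$ such that $r_0/s$ is an integer and $c_0c_1s^{-2}\ge2C_1$. Set $a_N=\min(r_0/2,b_Ns)$. Tile the complement of $S_0$ by squares $S$ of side $s$, and let $w_S$ be the minimum of $e^{-r}$ on $S$. Since $s\le\frac14$, we have $e^{-r}\le2w_S$ on $S$.

Let $n_S(z)$ be the number of $j\ge2$ with $z_j\in z_1+S$. Fix $z_1$, the set $J$ of these indices, and the variables $z_l$ with $l\notin J$. If $|J|\ge2$, Lemmas \ref{lem:exclusion} and \ref{lem:pauli} apply on $(z_1+S)^J$. Integrating over the fixed variables and summing over $J$ gives
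\[
\sum_{j\ge2}\int_{\{z_j\in z_1+S\}}e_j\,dz\ge\frac{c_0}{s^2}\int(n_S-1)_+\,\rho^2\,dz.
\]
Inserting this into \eqref{eq:outside}, we conclude that
\[
I(u)\ge2C_1\epsilon\sum_Sw_S\int\big((n_S-1)_+-n_S\big)\rho^2\,dz\ge-2C_1\epsilon\sum_Sw_S\,\norm u^2.
\]
The constant $C_0=2C_1\sum_Sw_S$ is finite and universal.
\end{proof}

\section{Inequalities for the finite gas}\label{sec:finite}

From now on we assume that
\[
0<\beta<\beta_*:=2+\min\Big\{\frac12,\frac1{4C_0}\Big\}.
\]
We fix $N\ge2$ and a tame potential $\Phi$, and we take $a\le a_N$.

Permutations act by pull-back on $(0,q)$-forms with coefficients in $L^2(e^\psi)$. The action is unitary and commutes with $\db$. We work throughout with \emph{alternating} functions and forms, on which each permutation acts by its sign. If $\eta=\sum_i\eta_i\,d\bar z_i$ is alternating, then $\eta_i$ is antisymmetric in the variables other than $z_i$.

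Let $\db$ have its maximal domain, let $\db^*$ be its adjoint, and put $Q(\eta)=\norm{\db\eta}^2+\norm{\db^*\eta}^2$ for alternating $(0,1)$-forms $\eta$. We use two standard facts \cite[Sections 4.1 and 4.2]{Ho}. First, smooth compactly supported forms are dense in the domain of $Q$; by averaging over permutations they can be taken alternating. Second, on such forms the Bochner-Kodaira identity holds:
\begin{equation}\label{eq:BK}
Q(\eta)=\sum_{i,j}\norm{\db_j\eta_i}^2+\int\Big(\sum_{i,j}\partial_i\db_j\Phi\;\eta_i\bar\eta_j-\epsilon\sum_{i<j}k_{ij}|\eta_i-\eta_j|^2\Big)e^\psi.
\end{equation}
For fixed $a$ and $N$ the zero order term is bounded. Hence \eqref{eq:BK} extends to the domain of $Q$, and the graph norm is equivalent to $(\norm\eta^2+\sum_{i,j}\norm{\db_j\eta_i}^2)^{1/2}$.

\begin{prop}\label{prop:gap}
We have $Q(\eta)\ge\frac14\norm\eta^2$. If $\Phi=|z|^2$, then $Q(\eta)\ge\frac34\norm\eta^2$.
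\end{prop}

\begin{proof}
We may assume that $\eta$ is smooth with compact support. The complex Hessian of $\Phi$ is at least $\lambda$, where $\lambda=\frac12$ in general and $\lambda=1$ for $\Phi=|z|^2$. If $\epsilon\le0$, then \eqref{eq:BK} gives $Q(\eta)\ge\lambda\norm\eta^2$. If $\epsilon>0$, we use $|\eta_i-\eta_j|^2\le2|\eta_i|^2+2|\eta_j|^2$ to get
\[
Q(\eta)\ge\lambda\norm\eta^2+\sum_i\Big(\sum_j\norm{\db_j\eta_i}^2-2\epsilon\sum_{j\ne i}\int k_{ij}|\eta_i|^2e^\psi\Big).
\]
Proposition \ref{prop:impurity}, with $z_i$ as the impurity, bounds the $i$-th bracket below by $-\frac14\norm{\eta_i}^2$.
\end{proof}

Consequently the self-adjoint operator $\Box=\db\db^*+\db^*\db$ associated with $Q$ is invertible, with $\norm{\Box^{-1}}\le4$.

\begin{lem}\label{lem:HS}
Let $f,g$ be regular. Assume that $f$ has degree $m\le1$ and is orthogonal to $1$ and $Z$ in $L^2(\nu^{\Phi,a})$. Then
\[
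\inner{\V f}{\V g}=\inner{\Box^{-1}(\V\db f)}{\V\db g}.
\]
\end{lem}

\begin{proof}
An antisymmetric entire function has the form $\V P$, with $P$ symmetric and entire. The component of $P$ of degree $m$ vanishes if $m<0$, is constant if $m=0$, and is a multiple of $Z$ if $m=1$. Since $\nu^{\Phi,a}$ is rotation invariant, $\V f$ is therefore orthogonal to the kernel of $\db$.

Let $\alpha=\db(\V f)=\V\db f$ and $\omega=\Box^{-1}\alpha$. The form $\alpha-\db\db^*\omega=\db^*\db\omega$ is both closed and orthogonal to all closed forms, so it vanishes. Thus $\V f-\db^*\omega$ lies in the kernel of $\db$. It is also orthogonal to this kernel, hence $\V f=\db^*\omega$. Now take the inner product with $\V g$.
\end{proof}

For a bounded function $w:\C\to\R$ and a vector $\eta=(\eta_i)_{i\le N}$, we write $e^w\eta$ for the vector with components $e^{w(z_i)}\eta_i$. We denote by $\norm\cdot_2$ the norm of $L^2(\nu_N)$.

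\begin{prop}\label{prop:finite}
\begin{enumerate}[i)]
\item If $f$ is real, regular and of degree zero, then $\Var_{\nu^\Phi}(f)\le\E_{\nu^\Phi}|\nabla f|^2$.
\item Let $w$ be bounded and $1$-Lipschitz, and let $f,g$ be regular. If $f$ has degree $m\le1$ and is orthogonal to $1$ and $Z$ in $L^2(\nu_N)$, then
\[
|\E_{\nu_N}[f\bar g]|\le2\,\norm{e^w\db f}_2\,\norm{e^{-w}\db g}_2.
\]
\item Let $w$ be bounded, $1$-Lipschitz and radial. Then all real regular $f,g$ satisfy
\[
|\Cov_{\nu_N}(f,g)|\le\norm{e^w\nabla f}_2\,\norm{e^{-w}\nabla g}_2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
i) Apply Lemma \ref{lem:HS} with both functions equal to $f$ minus its mean under $\nu^{\Phi,a}$. Use $\norm{\Box^{-1}}\le4$ and $|\db f|^2=\frac14|\nabla f|^2$, and let $a\to0$.

ii) Take $\Phi=|z|^2$. By mollification we may assume that $w$ is smooth. Then the maps $\eta\mapsto e^{\pm w}\eta$ preserve the domain of $Q$. Writing $w_i=w(z_i)$, the polarised form of \eqref{eq:BK} gives
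\[
\Re Q(e^{-w}\eta,e^w\eta)=Q(\eta)-\sum_i\norm{\eta_i\,\db w(z_i)}^2+2\epsilon\sum_{i<j}\int k_{ij}\big(\cosh(w_i-w_j)-1\big)\Re(\eta_i\bar\eta_j)\,e^\psi.
\]
We have $|\db w|^2\le\frac14$ and $|\epsilon|\le2$. By \eqref{eq:ell}, $k_{ij}(\cosh(w_i-w_j)-1)\le k_{ij}|z_i-z_j|^2\le a$. Proposition \ref{prop:gap} therefore yields
\[
\Re Q(e^{-w}\eta,e^w\eta)\ge(\tfrac12-2aN)\norm\eta^2.
\]
For $\eta=e^w\Box^{-1}\alpha$ the left side equals $\Re\inner{e^w\alpha}\eta$. Hence, for small $a$,
\[
\norm{e^w\Box^{-1}\alpha}\le(\tfrac12-2aN)^{-1}\norm{e^w\alpha}.
\]
To make $f$ orthogonal to $1$ and $Z$ under $\nu^{\Phi,a}$, subtract a constant if $m=0$, or a multiple of $Z$ if $m=1$. This does not change $\db f$, and the coefficient tends to zero with $a$. The claim follows from Lemma \ref{lem:HS} and the Cauchy-Schwarz inequality as $a\to0$.

iii) Let $f,g$ have mean zero. Their components $f_m(z)=\frac1{2\pi}\int_0^{2\pi}f(e^{it}z)e^{-imt}dt$ and $g_m$ are regular of degree $m$, and $f_{-m}=\bar f_m$, $g_{-m}=\bar g_m$. By ii),
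\[
|\Cov_{\nu_N}(f,g)|\le2\sum_{m\le0}|\E_{\nu_N}[f_m\bar g_m]|\le4\sum_{m\le0}\norm{e^w\db f_m}_2\,\norm{e^{-w}\db g_m}_2.
\]
As $w$ is radial, $e^w\db f_m$ is the component of degree $m+1$ of $e^w\db f$. These components are orthogonal, and the same holds for $g$. So the right side is at most $4\norm{e^w\db f}_2\norm{e^{-w}\db g}_2=\norm{e^w\nabla f}_2\norm{e^{-w}\nabla g}_2$.
\end{proof}

Since part i) holds for all tame potentials, it improves itself to Gaussian concentration.

\begin{cor}\label{cor:conc}
Let $A\subset\C^N$ be closed and invariant under permutations and under the rotations $z\mapsto e^{it}z$. If $\mu_N(A)>0$, then
\[
\E_{\mu_N}\big[\operatorname{dist}(z,A)^2\big]\le\frac1\kappa\Big(12\log\frac1{\mu_N(A)}+1\Big).
\]
\end{cor}

\begin{proof}
By scaling it suffices to prove this for $\nu_N$, with $\kappa$ replaced by $1$. Let $f$ be real, symmetric, of degree zero and $L$-Lipschitz. Consider its Lasry-Lions regularisation \cite{LL86}
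\[
\hat f(z)=\sup_y\inf_x\Big(f(x)+\tfrac14|x-y|^2-\tfrac12|y-z|^2\Big).
\]
It has the same symmetries, is $L$-Lipschitz, and satisfies $|\hat f-f|\le L^2$. Clearly $\hat f+\frac12|z|^2$ is convex. The function $\hat f-\frac12|z|^2$ is concave: it is the supremum over $y$ of
\[
\inf_x\Big(f(x)+\tfrac14|x-y|^2-\tfrac14|y|^2\Big)-\tfrac14|y-2z|^2,
\]
which is jointly concave in $(y,z)$.

Mollify $\hat f$ with a radial kernel of small support. This gives a regular $L$-Lipschitz function $\chi$ of degree zero, with $|\chi-f|\le\frac54L^2$ and with real Hessian between $-1$ and $1$. Its complex Hessian then lies between $-\frac12$ and $\frac12$. So $\Phi_s=|z|^2-s\chi$ is tame for $0\le s\le1$, and Proposition \ref{prop:finite} i) gives
\[
\log\E_{\nu_N}e^{\chi-\E\chi}=\int_0^1(1-s)\Var_{\nu^{\Phi_s}}(\chi)\,ds\le\tfrac12L^2.
\]
It follows that $\log\E_{\nu_N}e^{f-\E f}\le3L^2$.

Now let $d=\operatorname{dist}(\cdot,A)$ and $f=-td$ with $t>0$. Then $\nu_N(A)\le\E e^{-td}\le\exp(-t\,\E d+3t^2)$. Optimising in $t$ gives $(\E d)^2\le12\log(1/\nu_N(A))$. Finally, $\Var_{\nu_N}(d)\le1$ by Proposition \ref{prop:finite} i) and mollification.
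\end{proof}

\section{The stationary limit}\label{sec:limit}

We first turn matchings of $N$ points into stationary couplings.

\begin{lem}\label{lem:stationarise}
Let $X,Y$ be random vectors in $\C^N$, given for $N$ in some infinite set. Assume that $\E L_N(X)\to\P$ and $\E L_N(Y)\to\mathsf R$ weakly, and that $\limsup\frac1N\E|X-Y|^2\le K<\infty$. Then there is a jointly stationary triple $(\xi,\xi',\q)$ as in \eqref{eq:W} whose cost is at most $K$.
\end{lem}

\begin{proof}
Let $U$ be uniform on $B_{r_N}$ and independent of $(X,Y)$. Put $\q_N=\sum_i\delta_{(X_i-U,\,Y_i-U)}$. Its marginals $\xi_N,\xi'_N$ have the laws $\E L_N(X)$ and $\E L_N(Y)$. Since the density of $U$ is at most $1/N$, every Borel set $B$ satisfies
\begin{equation}\label{eq:localcost}
\E\int_{B\times\C}|x-y|^2d\q_N\le\frac{|B|}N\,\E|X-Y|^2,
\end{equation}
and likewise for $\C\times B$.

The triples $(\xi_N,\xi_N',\q_N)$ are tight for the vague topology. Let $(\xi,\xi',\q)$ be a limit point in law. It is jointly stationary, because the total variation distance between the laws of $U$ and $U+x$ tends to zero for each $x$.

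To identify the marginals of $\q$, let $\phi\in C_c(\C)$ take values in $[0,1]$ and be supported in $B_r$. Let $\chi_R\in C_c(\C)$ take values in $[0,1]$ and equal $1$ on $B_R$, where $R>r$. By \eqref{eq:localcost} and Fatou's lemma,
\[
\E\Big|\xi(\phi)-\int\phi(x)\chi_R(y)\,d\q\Big|\le\frac{K|B_r|}{(R-r)^2}.
\]
Letting $R\to\infty$, we see that the first marginal of $\q$ is $\xi$. In the same way the second is $\xi'$. The bound on the cost follows from \eqref{eq:localcost} and lower semicontinuity, applied to open squares containing $\Lambda_1$.
\end{proof}

The space of such triples, with the vague topology and the diagonal shift, is an admissible probability space in the sense of \cite{HM24}.

Corollary \ref{cor:conc} only concerns rotation invariant sets. The next lemma shows that this restriction is harmless.

\begin{lem}\label{lem:rotate}
Let $Y\sim\mu_N$, and let $T$ be any random angle on the same probability space. The laws $\E L_N(Y)$ are tight. If they converge to $\P_*$ along a subsequence, then so do the laws $\E L_N(e^{iT}Y)$.
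\end{lem}

\begin{proof}
The intensity measure of $\E L_N(Y)$ is at most Lebesgue measure, which gives tightness. For $0\le\phi\in C_c^\infty(\C)$ put
\[
f_\phi(z)=\int e^{-\xi(\phi)}\,L_N(z)(d\xi)=\frac1N\int_{B_{r_N}}\exp\Big(-\sum_i\phi(z_i-x)\Big)dx.
\]
Then $|\nabla_if_\phi|\le\norm{\nabla\phi}_{L^1}/N$. Proposition \ref{prop:finite} iii) with $w=0$ gives $\Var_{\mu_N}(f_\phi)=O(1/N)$. By rotation invariance, $f_\phi(e^{it}Y)$ has the same law for every fixed $t$.

Moreover, $f_\phi(e^{it}z)=f_{\phi(e^{it}\cdot)}(z)$ and $|f_\phi-f_{\phi'}|\le\norm{\phi-\phi'}_{L^1}$. So the maps $t\mapsto f_\phi(e^{it}z)$ are equicontinuous, uniformly in $z$ and $N$. It follows that
\[
\E\sup_t\big|f_\phi(e^{it}Y)-\E f_\phi(Y)\big|\longrightarrow0.
\]
Thus the Laplace functionals of $\E L_N(e^{iT}Y)$ and $\E L_N(Y)$ have the same limits.
\end{proof}

We can now prove part (1) of Theorem \ref{thm:main}.

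\begin{thm}\label{thm:talagrand}
The functional $\F_\beta$ has a unique minimiser $\P_\beta\in\mathcal P_s$, and \eqref{eq:talagrand} holds for all $\P\in\mathcal P_s$. Furthermore, $\E_{\mu_N}L_N\to\P_\beta$.
\end{thm}

\begin{proof}
Let $Y\sim\mu_N$, and fix a subsequence along which $\E L_N(Y)$ converges to some $\P_*$. Let $\P\in\mathcal P_s$ be such that $J=\F_\beta(\P)-\min\F_\beta$ is finite.

Metrise the weak topology. By Theorem \ref{thm:LS} there are closed balls $O_N$ around $\P$, with radii tending to zero slowly, such that the sets $A_N=\{z:L_N(z)\in O_N\}$ satisfy
\[
\limsup_{N\to\infty}\frac1N\log\frac1{\mu_N(A_N)}\le J.
\]
Each $A_N$ is closed and symmetric. Choose $X\in A_N$ and $T\in[0,2\pi]$, measurably in $Y$, so as to minimise $|X-e^{iT}Y|$. The minimal value is the distance from $Y$ to the set $\bigcup_te^{it}A_N$, to which Corollary \ref{cor:conc} applies. Hence
\[
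\limsup_{N\to\infty}\frac1N\,\E|X-e^{iT}Y|^2\le\frac{12}\kappa J=\frac{24}{\pi\beta}J\le\frac8\beta J.
\]
Since $X\in A_N$, we have $\E L_N(X)\to\P$. By Lemma \ref{lem:rotate}, $\E L_N(e^{iT}Y)\to\P_*$ along the subsequence. Lemma \ref{lem:stationarise} now provides a stationary coupling of $\P$ and $\P_*$ of cost at most $8J/\beta$.

If $\P$ is a minimiser, the cost is zero. Then $\q$ is concentrated on the diagonal, so $\P=\P_*$. Minimisers exist, and $\P_*$ was an arbitrary limit point. Therefore the minimiser is unique and is the only limit point. For general $\P$, the bound on the cost is \eqref{eq:talagrand}.
\end{proof}

One consequence is that the equilibria move through the Ginibre process with finite kinetic energy.

\begin{cor}
For $0<\beta_0<\beta_1<\dots<\beta_n<\beta_*$,
\[
\sum_{i=1}^n\frac{\W_2^2(\P_{\beta_{i-1}},\P_{\beta_i})}{\beta_i-\beta_{i-1}}\le\frac4{\beta_0}\big(\mathcal W(\P_{\beta_0})-\mathcal W(\P_{\beta_n})\big).
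\]
\end{cor}

\begin{proof}
For $\beta<\beta'$ we have $\F_{\beta'}=\F_\beta+\frac12(\beta'-\beta)\mathcal W$ and $\F_\beta(\P_\beta)\le\F_\beta(\P_{\beta'})$. So \eqref{eq:talagrand} at $\beta'$ gives
\[
\W_2^2(\P_\beta,\P_{\beta'})\le\frac4{\beta'}(\beta'-\beta)\big(\mathcal W(\P_\beta)-\mathcal W(\P_{\beta'})\big).
\]
Apply this to consecutive values, use $\beta_i\ge\beta_0$, and sum.
\end{proof}

It remains to remove the spatial average from the convergence in Theorem \ref{thm:talagrand}. For this we show that the finite gas is translation invariant in the bulk, up to exponentially small errors.

\begin{prop}\label{prop:flat}
Let $F$ be a cylinder function and $0<\delta<\frac14$. There is a constant $C$ such that, for all large $N$,
\[
\sup_{|x|\le(1-4\delta)r_N}\big|\E_{\mu_N}F(\theta_x\xi_z)-\E_{\mu_N}F(\xi_z)\big|\le CN^{3/2}e^{-\delta\sqrt{\beta N/2}}.
\]
\end{prop}

\begin{proof}
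We rescale and work under $\nu_N$, where $r_N$ becomes $R=\sqrt{\beta N/2}$. Put $F_x(z)=F(\theta_x\xi_z)$. The factor $|\V|^\beta$ is invariant under simultaneous translation of all particles. Hence, for regular $f$,
\begin{equation}\label{eq:ibp}
\E\sum_i\partial_if=\E[f\bar Z].
\end{equation}
In particular $\E|Z|^2=N$ and $\partial_x\E F_x=-\E[F_x\bar Z]$. As $F$ is real, it suffices to show that $|\E[F_xZ]|\le CNe^{-\delta R}$ for $|x|\le(1-4\delta)R$.

Let $\chi$ be smooth, real and radial, equal to $1$ on $B_{1-2\delta}$ and supported in $B_{1-\delta}$. Define
\[
G=\sum_iz_i\,\chi(z_i/R),\qquad\lambda_N=\frac1N\,\E[G\bar Z].
\]
By \eqref{eq:ibp} and \eqref{eq:LLN}, $\lambda_N\to\frac1\pi\int_{B_1}\partial(z\chi)=0$. Now write
\[
(1-\lambda_N)Z=f_1+\bar f_2,\qquad f_1=G-\lambda_NZ,\qquad f_2=\overline{Z-G}.
\]
The functions $f_1$ and $f_2$ are regular, of degrees $1$ and $-1$, and both are orthogonal to $1$ and $Z$. The derivatives $\db_if_1$ and $\db_if_2$ are bounded uniformly in $N$, and they vanish when $|z_i|<(1-2\delta)R$. On the other hand, $\db_iF_x$ is uniformly bounded and, for large $N$, vanishes when $|z_i|>(1-3\delta)R$.

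Apply Proposition \ref{prop:finite} ii) with a $1$-Lipschitz function $w$ that equals $0$ on $B_{(1-3\delta)R}$ and $-\delta R$ outside $B_{(1-2\delta)R}$. It gives $|\E[f_1F_x]|+|\E[f_2F_x]|\le CNe^{-\delta R}$, which proves the claim.
\end{proof}

Together with Theorem \ref{thm:talagrand}, the next corollary completes the proof of Theorem \ref{thm:main}.

\begin{cor}
Statements (2) and (3) of Theorem \ref{thm:main} hold.
\end{cor}

\begin{proof}
Let $F=e^{-\xi(\phi)}$ with $0\le\phi\in C_c^\infty(\C)$. By Theorem \ref{thm:talagrand}, the average of $\E_{\mu_N}F(\theta_x\xi_z)$ over $x\in B_{r_N}$ converges to $\E_{\P_\beta}F$. The annulus $B_{r_N}\setminus B_{(1-4\delta)r_N}$ takes up at most a fraction $8\delta$ of the disc, and $0\le F\le1$. So Proposition \ref{prop:flat} gives
\[
\limsup_{N\to\infty}\big|\E_{\mu_N}F(\xi_z)-\E_{\P_\beta}F\big|\le8\delta
\]
for every $\delta$. Hence $\E_{\mu_N}F(\xi_z)\to\E_{\P_\beta}F$. By Proposition \ref{prop:flat} again, $\E_{\mu_N}F(\theta_{x_N}\xi_z)$ has the same limit. This proves (2).

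Next take $F=\xi(\phi)$ with $\phi\ge0$. The integral of $F(\theta_x\xi_z)$ over all $x\in\C$ is $N\int\phi$. Proposition \ref{prop:flat} therefore shows that $\E_{\mu_N}\xi_z(\phi)$ is bounded in $N$. By Proposition \ref{prop:finite} iii), the variance of $\xi_z(\phi)$ is at most $\kappa^{-1}\E_{\mu_N}\xi_z(|\nabla\phi|^2)$, so it is bounded as well. It follows that every cylinder function $F$ lies in $L^2(\P_\beta)$. It also follows, by uniform integrability, that $\E_{\mu_N}|\nabla F|^2\to\E_{\P_\beta}|\nabla F|^2$.

Finally, let $F$ and $G$ be as in (3). We apply Proposition \ref{prop:finite} iii) with a radial $1$-Lipschitz weight that equals $0$ on $B_{\sqrt\kappa R}$ and $\sqrt\kappa\,r$ outside $B_{\sqrt\kappa(R+r)}$. After undoing the scaling, this is the inequality in (3) with $\mu_N$ in place of $\P_\beta$. If $F$ and $G$ are bounded, it passes to the limit by (2) and the previous paragraph. In general, compose $F$ and $G$ with bounded smooth $1$-Lipschitz functions that vanish at $0$ and converge to the identity, and use dominated convergence.
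\end{proof}

\end{document}
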